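# Sharp effective properness of the log Ding functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a Kähler–Einstein log Fano pair of dimension $n$, we prove that the Ding (log $F$-) functional satisfies $D\ge c_n(1-1/\lambda)J_G$. Here $J_G$ is Aubin's functional modulo automorphisms, $\lambda$ is the first eigenvalue of the $\bar\partial$-Laplacian above $1$, and $c_n>0$ depends only on $n$. There is no additive constant. For smooth and conic metrics the coefficient is optimal up to the factor $c_n$.

## 1. Introduction

### Setting

Let $(X,\Delta)$ be a log Fano pair of dimension $n$. Thus $X$ is normal and projective, $\Delta\ge0$, the pair is klt, and $-(K_X+\Delta)$ is ample. The coefficients of $\Delta$ are rational, or real if $X$ is smooth. Put $U=X_{\rm reg}\setminus\operatorname{supp}\Delta$ and $G=\operatorname{Aut}_0(X,\Delta)$.

Let $\omega$ be a Kähler–Einstein metric of the pair. It has continuous local potentials, and on $U$ it is a smooth Kähler metric with $\operatorname{Ric}\omega=\omega$ [BBEGZ]. Write $\mathsf V=\int\omega^n$ and $\mu=\omega^n/\mathsf V$. For $u,v$ in the space $\mathcal E^1$ of finite energy $\omega$-psh functions, set
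$$\omega_u=\omega+i\partial\bar\partial u,\qquad \mathrm{MA}(u)=\frac{\omega_u^n}{\mathsf V},\qquad E(u)=\frac1{(n+1)\mathsf V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j},$$
$$J(u,v)=E(v)-E(u)+\int(u-v)\,\mathrm{MA}(v),\qquad J(u)=J(u,0).$$
So $J(u,v)$ is Aubin's $J$-functional of $\omega_u$ based at $\omega_v$. With $\mathrm{Ent}$ denoting relative entropy, the Ding and Mabuchi functionals are
$$D(u)=-E(u)-\log\int e^{-u}d\mu,\qquad M(u)=\mathrm{Ent}(\mathrm{MA}(u)|\mu)-J(0,u).$$
For $g\in G$ define the bounded function $k_g$ by $g^*\mu=e^{-k_g}\mu$, so that $g^*\omega=\omega_{k_g}$. Put
$$J_G(u)=\inf_{g\in G}J(u,k_g).$$

Let $L=\bar\partial^*\bar\partial$ be the self-adjoint operator of the closed form
$$Q(f)=\int_U|\bar\partial f|_\omega^2\,d\mu\quad\text{on}\quad W=\{f\in L^2(U,\mu;\mathbb C):\bar\partial f\in L^2\}.$$
On $U$ it is $-g^{i\bar j}\partial_i\partial_{\bar j}$. Its spectrum is discrete (Lemma 3.1). For smooth and conic metrics it is the usual Friedrichs extension (§7). Define
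$$\lambda=\text{the least eigenvalue of }L\text{ greater than }1,\qquad\kappa=1-1/\lambda .$$

### Previous results

For smooth Kähler–Einstein manifolds without holomorphic vector fields, the inequality $D\ge\varepsilon J-C$ is due to Tian [Ti] and, in this linear form, to Phong–Song–Sturm–Weinkove [PSSW]. Tian and Zhu [TZ] proved it for conic metrics along a smooth divisor. Darvas–Rubinstein [DR1] allowed automorphisms and obtained
$$D\ge\varepsilon J_G-C.\tag{1.1}$$
Darvas [Da] extended this to log Fano pairs. Li–Sun–Wang–Zhou [LSWZ] recently settled the equality case of Berndtsson's convexity theorem for unbounded potentials, and with it uniqueness for twisted Kähler–Einstein currents in big classes. These results give no values for $\varepsilon$ or $C$.

K. Zhang [Zh] and Darvas–Zhang [DZ] identified the optimal Moser–Trudinger exponent, again with an unspecified additive constant, with the invariant $\delta(X,\Delta)$. The only versions of (1.1) with $C=0$ that I know are in dimension one. There Andreasson–Berman–Svensson [ABS] announce the sharp inequality $M\ge J_G$ on $\mathbb P^1$.

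### New results

Below, $c_n$ and $C_n$ denote positive constants that depend only on $n$.

**Theorem A.**

1. For every Kähler–Einstein log Fano pair and every $u\in\mathcal E^1$,
$$c_n\,\kappa\,J_G(u)\le D(u)\le J_G(u).$$
2. Suppose $X$ is smooth and $\Delta$ has simple normal crossing support. Then the largest constant $c^*$ such that $D\ge c^*J_G$ on $\mathcal E^1$ satisfies $c_n\kappa\le c^*\le\kappa$.

Thus $C=0$ in (1.1), and $\varepsilon$ depends on the volume, the cone angles and the singularities only through $\lambda$. The constant $c_n$ can be computed from the proof, but I have not optimized it. I do not claim the bound $c^*\le\kappa$ for all singular pairs; see Remark 7.1.

In the setting of [TZ], let $\omega_\phi$ be the conic Kähler–Einstein metric, $\sigma$ its Einstein constant, and $\lambda_1$ the first positive eigenvalue of its $\bar\partial$-Laplacian. There $G$ is trivial, so $\lambda_1>\sigma$ by §3. Taking $\omega=\sigma\omega_\phi$ and $u=\sigma(\psi-\phi)$, the main theorem of [TZ] improves to
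$$F_{\omega_0,\sigma}(\psi)-F_{\omega_0,\sigma}(\phi)\ \ge\ c_n\Big(1-\frac{\sigma}{\lambda_1}\Big)\,I_{\omega_\phi}(\psi-\phi).$$

**Corollary B.**

1. Put $H_G(u)=\inf_{g\in G}\mathrm{Ent}(\mathrm{MA}(u)|g^*\mu)$. Then $c_n\kappa H_G\le M\le H_G$ on $\mathcal E^1$.
2. If $G$ is trivial and $\gamma=1+c_n\kappa$, then $\int e^{-\gamma(u-E(u))}d\mu\le1$ on $\mathcal E^1$. In particular, $\delta(X,\Delta)\ge1+c_n(1-1/\lambda)$.

The Ricci iteration of Rubinstein [Ru] is known to converge when $M$ is proper [BBEGZ]. On Kähler–Einstein Fano manifolds it converges after pulling back by automorphisms [DR2]. We remove the automorphisms and obtain a rate. Write $\mu_u=e^{-u}\mu/\int e^{-u}d\mu$.

**Theorem C.** Let $u_0$ be a bounded $\omega$-psh function and let $\mathrm{MA}(u_{j+1})=\mu_{u_j}$. There are a Kähler–Einstein metric $\omega_{u_\infty}$ and a constant $C$ such that $J(u_j,u_\infty)\le C(1-c_n\kappa)^j$ for all $j$.

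The proof has two main ingredients. The first is a quantitative form of Berndtsson's convexity theorem (Proposition 4.1). The second is that the basic pluripotential estimates relative to a Kähler–Einstein metric depend only on $n$ (§5). Inequality (1.1) is not used.

## 2. Standard facts

Facts (F1)–(F3) can be found in [BBGZ, BBEGZ, Be] and the papers indicated. They are applied on a resolution of $X$, where $\mu$ has an $L^p$ density for some $p>1$.

**(F1)** $E$ is increasing, upper semicontinuous, and continuous along decreasing sequences. Put
$$I(u,v)=J(u,v)+J(v,u)=\int(u-v)(\mathrm{MA}(v)-\mathrm{MA}(u)).$$
Then $I(u,\max(u,-j))\to0$, and
$$0\le J(u,v)\le nJ(v,u),\qquad I(u,w)\le C_n\big(I(u,v)+I(v,w)\big).\tag{2.1}$$
For bounded $u$ we have $J(u)\le\operatorname{osc}u$, $Q(u)\le(n+1)J(u)$, and Ding's inequality $J(u/2)\le2^{-1-1/n}J(u)$. The quantity $\sup u-\int u\,d\mu$ is bounded above on $\omega$-psh functions.

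**(F2)** If $f\mu$ is a probability measure with $f$ bounded, then $\mathrm{MA}(w)=f\mu$ has a bounded solution, unique up to a constant [EGZ]. It satisfies $\omega_w\wedge\omega^{n-1}\ge f^{1/n}\omega^n$ [Di]. For bounded $u,v$, the comparison principle states that $\int_{\{u<v\}}\mathrm{MA}(v)\le\int_{\{u<v\}}\mathrm{MA}(u)$.

**(F3)** A family $(u_t)_{0<t<1}$ is a *subgeodesic* if $u_{\log|\zeta|}(x)$ is $\omega$-psh in $(x,\zeta)$. For bounded $u$, the geodesic from $0$ to $u$ is a subgeodesic satisfying
$$E(u_t)=tE(u),\qquad\max\{t\inf u,\ u-(1-t)\sup u\}\le u_t\le tu.\tag{2.2}$$

**(F4)** (Hörmander, Demailly [De].) Let $N$ be a manifold admitting a complete Kähler metric, and $\nu$ a smooth volume form with $\theta=\operatorname{Ric}\nu>0$. Every $\bar\partial$-closed $(0,1)$-form $\alpha$ with $\int|\alpha|^2_\theta d\nu<\infty$ equals $\bar\partial f$ for some $f$ with $\int|f|^2d\nu\le\int|\alpha|_\theta^2d\nu$.

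**(F5)** (Demailly; see [BK].) Let $\theta$ be a smooth real $(1,1)$-form on a complex manifold with Hermitian form $\beta$. On any relatively compact open set, a bounded $\theta$-psh function is a decreasing limit of smooth $(\theta+\varepsilon_j\beta)$-psh functions with $\varepsilon_j\to0$.

Two identities follow directly from the definitions. The second belongs to Berman's thermodynamical formalism [Bm]:
$$J(u,w)=J(u)+J(0,w)+\int u\,(\mathrm{MA}(w)-\mu),\tag{2.3}$$
$$D(z)+\mathrm{Ent}(\mathrm{MA}(w)|\mu_z)=M(w)+J(z,w).\tag{2.4}$$
Taking $z=w$ gives $M\ge D$. For bounded $u$, define $Tu$ up to a constant by $\mathrm{MA}(Tu)=\mu_u$. Then
$$D(u)=M(Tu)+J(u,Tu)\ge D(Tu)+J(u,Tu).\tag{2.5}$$

The group $G$ acts by $g\cdot u=u\circ g+k_g$. This action preserves $J(\cdot,\cdot)$ and commutes with $T$. Moreover $\mu_{g\cdot u}=g^*\mu_u$ and $D(g\cdot u)=D(u)-E(k_g)$.

Write $\omega=\omega_0+i\partial\bar\partial\varphi$ with $\omega_0$ a Kähler form on $X$. Choose sections $s_j$ of an ample bundle that generate the ideal of $X\setminus U$. After scaling them, and for small $c>0$, the function $\rho_0=c\log\sum|s_j|^2$ is negative and $\omega_0$-psh. Then $\rho=\rho_0-\varphi-\text{const}\le-1$ is $\omega$-psh, smooth on $U$, and tends to $-\infty$ along $X\setminus U$. The Kähler metric
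$$\hat\omega=2\omega-i\partial\bar\partial\log(-\rho)\ge\omega+\rho^{-2}\,i\partial\rho\wedge\bar\partial\rho$$
is complete on $U$.

We write $\widetilde\max$ for a regularized maximum. It lies between $\max$ and $\max+1$, and equals $\max$ when its arguments differ by at least $1$.

## 3. Linear estimates

Unmarked norms are taken with respect to $\omega$ and $\mu$. Put $V_F=g^{i\bar j}F_{\bar j}\partial_i$, so that $\langle\bar\partial f,\bar\partial F\rangle_\omega=\overline{V_F}(f)$ pointwise. Let
$$\mathcal T_B=\{\psi\in C_c^\infty(U):0\le\psi\le B,\ \omega_\psi>0\}.$$
For $\psi\in\mathcal T_B$ we have $e^{-B}\mu\le\mu_\psi\le e^B\mu$ and $\operatorname{Ric}\mu_\psi=\omega_\psi$. Constants $C_B$ depend only on $B$.

Since $\Delta\ge0$, the measure $\mu$ locally dominates a multiple of Lebesgue measure on $X_{\rm reg}$. Hence $L^2(\mu)$ holomorphic functions extend across $\Delta$ and then, by normality, across $X_{\rm sing}$. In particular $\ker L=\mathbb C$.

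**Lemma 3.1.** The inclusion $W\subset L^2(\mu)$ is compact.

*Proof.* The argument is that of Catlin's property (P). Embed $X$ in projective space and fix $N\ge1$. Cover $X$ by its intersections $\Omega$ with finitely many small balls. Choose these so that the half-size balls still cover, the overlap is bounded independently of $N$, and $\omega=i\partial\bar\partial\phi$ on each $\Omega$ with $\operatorname{osc}\phi\le1/N$.

The manifold $\Omega\cap U$ admits a complete Kähler metric. By (F4) with $\nu=e^{-N\phi}\mu$, each $f\in W$ splits there as $f'+f''$, where $f'$ is holomorphic and
$$\int_\Omega|f''|^2d\mu\le\frac eN\int_\Omega|\bar\partial f|^2d\mu .$$
The function $f'$ extends to $\Omega$. By the closed graph theorem and Montel's theorem, $L^2$-bounded families of holomorphic functions on $\Omega$ are normal. So a bounded sequence in $W$ has a subsequence with $\limsup\|f_i-f_j\|^2\le C/N$, with $C$ independent of $N$. A diagonal argument finishes the proof. ∎

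As in [Be], we now solve a divergence equation in which the weight varies but the background metric stays fixed.

**Lemma 3.2.** Let $\psi\in\mathcal T_B$, and let $h\in L^2$ be smooth with $\int h\,d\mu_\psi=0$. There is a smooth $F\in\operatorname{Dom}L$ such that $V=V_F$ satisfies $LF+V\psi=h$ and
$$\int\bar V(f)\,d\mu_\psi=\int f\bar h\,d\mu_\psi\quad\text{for all }f\in W,\tag{3.1}$$
$$\int\big(|V|^2_{\omega_\psi}+|\bar\partial V|_\omega^2\big)d\mu_\psi\le\int|h|^2d\mu_\psi.\tag{3.2}$$

*Proof.* Work with the complete metric $\omega^\varepsilon=\omega+\varepsilon\hat\omega$ and the measure $\mu_\psi$. Since $h\perp\ker\bar\partial$, there are $(0,1)$-forms $\alpha_\varepsilon\in\operatorname{Dom}\bar\partial_\varepsilon^*$ with $h_\varepsilon=\bar\partial_\varepsilon^*\alpha_\varepsilon\to h$ in $L^2$. Projecting onto $\ker\bar\partial$ does not change $h_\varepsilon$, so we may assume $\bar\partial\alpha_\varepsilon=0$.

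Let $V_\varepsilon$ be the $(1,0)$-field that is $\omega^\varepsilon$-dual to $\alpha_\varepsilon$. By completeness, compactly supported forms are dense in the graph norm of $\bar\partial$ and $\bar\partial^*_\varepsilon$. The Bochner–Kodaira formula therefore gives
$$\int\big(|V_\varepsilon|^2_{\omega_\psi}+|\bar\partial V_\varepsilon|^2_{\omega^\varepsilon}\big)d\mu_\psi\le\int|h_\varepsilon|^2d\mu_\psi .$$
The metrics $\omega_\psi$ and $\omega$ are uniformly equivalent, so a subsequence of $V_\varepsilon$ converges weakly in $L^2(\omega,\mu)$ to some $V$. Lower semicontinuity on compact sets gives (3.2). The $\omega$-dual form of $V$ is the local weak limit of $\alpha_\varepsilon$, so it is $\bar\partial$-closed. By (F4), $V=V_F$ for some $F\in W$.

For $f\in W$ we have $|\bar\partial f|_{\omega^\varepsilon}\le|\bar\partial f|_\omega$. Hence $\int\bar V_\varepsilon(f)d\mu_\psi=\int f\bar h_\varepsilon d\mu_\psi$, and (3.1) follows in the limit. Replacing $f$ by $e^\psi f$ in (3.1) shows that $F\in\operatorname{Dom}L$ and $LF=h-V\psi$. Elliptic regularity makes $F$ smooth. ∎

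We use the cutoffs $\chi_k=\vartheta(1+\rho/k)$, where $\vartheta$ is smooth and convex, vanishes on $(-\infty,0]$, and has $\vartheta(1)=1$. They satisfy $i\partial\bar\partial\chi_k\ge-(C/k)\omega$, so they lie in $\mathcal T_1$ for large $k$. Also $\chi_k\to1$ in $C^1_{\rm loc}(U)$, and $Q(\chi_k)=\int\chi_kL\chi_k\,d\mu\le Cn/k$.

**Lemma 3.3.** Let $F\in\operatorname{Dom}L$ be smooth and $V=V_F$. Then
$$\|V\|^2+\|\bar\partial V\|^2=\|LF\|^2,\tag{3.3}$$
$$\|V\psi\|^2+\int|V|^2_{\omega_\psi}d\mu\le C_B\|LF\|^2\quad\text{for all }\psi\in\mathcal T_B.\tag{3.4}$$

*Proof.* Apply Lemma 3.2 with $\psi=0$ and $h=LF$. Since $\ker L=\mathbb C$, this gives "$\le$" in (3.3).

In a unitary frame, $\nabla_{\bar j}V^i=F_{\bar i\bar j}$ is symmetric. Since $\operatorname{Ric}\omega=\omega$, we also have $\nabla_i\nabla_{\bar j}V^i=-(LF)_{\bar j}+F_{\bar j}$. For real $\chi\in C_c^\infty(U)$, integrating by parts in $\bar j$ and then in $i$ gives
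$$\int\chi_{i\bar j}V^i\overline{V^j}\,d\mu=\int V(\chi)\overline{LF}\,d\mu+\int\chi\big(|V|^2+|\bar\partial V|^2-\bar V(LF)\big)d\mu .$$
One more integration by parts yields a form of Siu's $\partial\bar\partial$-Bochner formula:
$$\int\chi_{i\bar j}V^i\overline{V^j}\,d\mu=\int\chi\big(|V|^2+|\bar\partial V|^2-|LF|^2\big)d\mu+2\operatorname{Re}\int V(\chi)\overline{LF}\,d\mu.\tag{3.5}$$

Take $\chi=\psi^2$ and use $i\partial\bar\partial\psi^2\ge2i\partial\psi\wedge\bar\partial\psi-2B\omega$. We get
$$2\|V\psi\|^2\le(2B+B^2)\|LF\|^2+4B\|V\psi\|\,\|LF\|.$$
This bounds the first term of (3.4). Taking $\chi=\psi$ then bounds the second.

Finally take $\chi=\chi_k$. The left side of (3.5) is at least $-C\|V\|^2/k$. The functions $V\chi_k$ are bounded in $L^2$ by (3.4) and tend to $0$ locally uniformly, so they tend to $0$ weakly. Letting $k\to\infty$ gives "$\ge$" in (3.3). ∎

By (3.3), the nonzero eigenvalues of $L$ are at least $1$. So for bounded $\omega$-psh $u$,
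$$\operatorname{Var}_\mu(u)\le Q(u)\le(n+1)J(u).\tag{3.6}$$

**Lemma 3.4.** If $F\in\ker(L-1)$, then $\operatorname{Re}V_F$ belongs to the Lie algebra $\mathfrak g$ of $G$.

*Proof.* By (3.3), $V=V_F$ is holomorphic on $U$.

Let $v\ge2$ be bounded, $\omega$-psh and smooth on $U$. The functions $\widetilde\max((1-2\varepsilon)v+\varepsilon\rho,0)$ lie in a fixed $\mathcal T_B$ and converge to $v$ in $C^2_{\rm loc}(U)$. By (3.4) and Fatou's lemma, $\int|V|^2_{\omega_v}d\mu<\infty$.

Take $v=e^{b\rho_0}-\varphi+\text{const}$ with $0<b\le1/2$. Then
$$\omega_v\ge\tfrac12\omega_0+b^2e^{b\rho_0}\,i\partial\rho_0\wedge\bar\partial\rho_0 .$$
The first term shows that $V$ is locally $L^2$ on $X_{\rm reg}$. So it extends to $X_{\rm reg}$, and to $X$ by normality.

Near a general point of a component $\{z=0\}$ of $\Delta$ with coefficient $a>0$, the second term shows that $|V(z)|^2|z|^{2bc-2-2a}$ is Lebesgue integrable. Choosing $bc\le a$ forces $V(z)=0$ on $\{z=0\}$. Thus $V$ is tangent to $\Delta$. ∎

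The next estimate is a stability version of Hörmander's inequality. Its constant depends on $\psi$ only through $B$.

**Proposition 3.5.** Let $\psi\in\mathcal T_B$, and let $h\in W$ be smooth and real with $\int h\,d\mu_\psi=0$. There is $\eta\in\mathfrak g$ such that
$$\kappa\int(h+\operatorname{div}_{\mu_\psi}\eta)^2d\mu_\psi\le C_B\int\big(|\bar\partial h|^2_{\omega_\psi}-h^2\big)d\mu_\psi .$$

*Proof.* Take $F$ and $V$ from Lemma 3.2. By (3.1) with $f=h$,
$$2\int h^2d\mu_\psi\le\int\big(|\bar\partial h|^2_{\omega_\psi}+|V|^2_{\omega_\psi}\big)d\mu_\psi .$$
Together with (3.2), this gives
$$e^{-B}\|\bar\partial V\|^2\le\int\big(|\bar\partial h|^2_{\omega_\psi}-h^2\big)d\mu_\psi .$$

Write $F=\text{const}+F_1+F'$, where $LF_1=F_1$ and $F'$ has spectrum in $[\lambda,\infty)$. By (3.3),
$$\|\bar\partial V\|^2=\|LF\|^2-\langle LF,F\rangle\ge\kappa\|LF'\|^2 .$$
Since $\operatorname{div}_{\mu_\psi}V_{F_1}=-LF_1-V_{F_1}\psi$, we have
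$$h+\operatorname{div}_{\mu_\psi}V_{F_1}=LF'+V_{F'}\psi .$$
By (3.4), the norm of the right side is at most $C_B\|LF'\|$. Take real parts and put $\eta=\operatorname{Re}V_{F_1}$, which lies in $\mathfrak g$ by Lemma 3.4. ∎

## 4. Quantitative convexity

Let $d(\nu,\nu')=\|\sqrt\nu-\sqrt{\nu'}\|_{L^2}$ be the Hellinger distance between probability measures. The group $G$ acts by isometries, so $d_G(\nu,\nu')=\inf_gd(\nu,g^*\nu')$ is a pseudometric. If $|u|,|v|\le B$, then
$$d(\mu_u,\mu_v)^2\le\mathrm{Ent}(\mu_u|\mu_v)\le C_B\|u-v\|^2.\tag{4.1}$$
The first inequality is standard. For the second, the entropy equals $\log\int e^{z}d\mu_u$ with $z=u-v-\int(u-v)d\mu_u$, and $e^z\le1+z+C_Bz^2$.

**Proposition 4.1.** Let $(u_t)$ be a subgeodesic with $|u_t|\le B$, and put $\Phi(t)=-\log\int e^{-u_t}d\mu$. Then $\Phi$ is convex. If $\Phi$ is differentiable at $a<b$, then
$$\kappa\,d_G(\mu_{u_a},\mu_{u_b})^2\le C_B\,(b-a)\big(\Phi'(b)-\Phi'(a)\big).$$

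Convexity itself is Berndtsson's theorem [Be].

*Proof. Step 1: smooth families.* Suppose $u_t=\psi_t\in\mathcal T_B$ is smooth in $(x,t)$ and supported in a fixed compact subset of $U$. Put $\nu_t=\mu_{\psi_t}$ and $h_t=\dot\psi_t-\int\dot\psi_t\,d\nu_t$. The subgeodesic condition says $\ddot\psi_t\ge|\bar\partial\dot\psi_t|^2_{\omega_{\psi_t}}$. So by Proposition 3.5, for each $t$ there is $\eta\in\mathfrak g$ with
$$\Phi''(t)=\int(\ddot\psi_t-h_t^2)\,d\nu_t\ge\frac\kappa{C_B}\int(h_t+\operatorname{div}_{\nu_t}\eta)^2d\nu_t .$$

Let $g_s$ be the flow of $\eta$. It acts as a strongly continuous unitary group on half-densities, and
$$g_s^*\sqrt{\nu_t}-\sqrt{\nu_t}=\frac12\int_0^sg_r^*\big((\operatorname{div}_{\nu_t}\eta)\sqrt{\nu_t}\big)\,dr .$$
Thus $g_s^*\sqrt{\nu_t}$ has $L^2$ derivative $\frac12(\operatorname{div}_{\nu_t}\eta)\sqrt{\nu_t}$ at $s=0$. The derivative of $\sqrt{\nu_{t+s}}$ at $s=0$ is $-\frac12h_t\sqrt{\nu_t}$. Therefore
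$$\limsup_{s\to0}\frac{d_G(\nu_{t+s},\nu_t)}{|s|}\le\big(C_B\Phi''(t)/\kappa\big)^{1/2}.$$
The function $t\mapsto d_G(\nu_a,\nu_t)$ is Lipschitz. Integrating its derivative and applying Cauchy–Schwarz proves the claim.

*Step 2: approximation.* Fix a compact interval $\Sigma\subset(0,1)$ and a small $\varepsilon>0$. The set $K=\{\varepsilon\rho\ge-2B-7\}$ is compact in $U$. Apply (F5) on the product of $U$ with the annulus, average over rotations of $\zeta$, and use Dini's argument. This gives a smooth function $\Psi_t(x)$ near $K\times\Sigma$ such that, with $t=\log|\zeta|$,
$$u_t\le\Psi_t\le B+1,\qquad\int_K(\Psi_t-u_t)\,d\mu\le\varepsilon,\qquad\omega+i\partial\bar\partial\Psi\ge-\tfrac\varepsilon2(\omega+i\partial\bar\partial t^2).$$
Set
$$\psi_t=\widetilde\max\big((1-2\varepsilon)\Psi_t+\varepsilon\rho+\varepsilon t^2+B+2,\ 0\big).$$
This vanishes near $\partial K$, and we extend it by zero. It satisfies $\omega+i\partial\bar\partial\psi\ge\frac\varepsilon2\omega$ in all variables. So it is a smooth subgeodesic in $\mathcal T_{2B+4}$, and Step 1 applies.

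As $\varepsilon\to0$, we have $\psi_t\to u_t+B+2$ boundedly and in measure, for each $t\in\Sigma$. Hence the measures converge in $d$. The convex functions $-\log\int e^{-\psi_t}d\mu$ converge pointwise to $\Phi+B+2$. So $\Phi$ is convex, and the derivatives converge at interior points of $\Sigma$ where $\Phi'$ exists. The inequality passes to the limit. ∎

Now let $(u_t)$ be the geodesic from $0$ to a bounded $u$. By (2.2), the function $D(u_t)=\Phi(t)-tE(u)$ is convex and continuous on $[0,1]$. Near $0$ we have $D(u_t)=J(u_t)+O(t^2)$, so its derivative at $0$ is nonnegative. Hence
$$0\le D(u_t)\le tD(u).\tag{4.2}$$
It follows that $M\ge D\ge0$ on $\mathcal E^1$, and so
$$J(0,w)\le\mathrm{Ent}(\mathrm{MA}(w)|\mu).\tag{4.3}$$
Since $\inf D=0$ and $D(g\cdot u)=D(u)-E(k_g)$, we get $E(k_g)=0$. Thus $D$ is $G$-invariant, and so is $M$ by (2.4). Jensen's inequality gives $D\le J$, hence $D\le J_G$.

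By convexity, the derivative of $D(u_t)$ on $(0,1-\tau]$ lies in $[0,D(u)/\tau]$. Letting $a\downarrow0$ and $b\uparrow1-\tau$ in Proposition 4.1, we obtain for $|u|\le B$ and $0<\tau<1$:
$$d_G(\mu,\mu_{u_{1-\tau}})^2\le\frac{C_B}{\kappa\tau}D(u).\tag{4.4}$$

## 5. Estimates depending only on the dimension

In this section all potentials are bounded and $\omega$-psh. The use of auxiliary Monge–Ampère equations is in the spirit of Kołodziej and of Guo–Phong–Tong [GPT].

Let $A$ be the least number $\ge1$ such that $\sup u\le\int u\,d\mu+A$ for all $u$. It is finite by (F1).

**Lemma 5.1.** Put $\alpha=(1-2^{-1/n})/2$. If $\sup u=0$ and $s>0$, then
$$\mu(u\le-s)\le e^{A/2-\alpha s}.\tag{5.1}$$
Moreover, $A\le C_n$.

*Proof.* Let $v=\max(u,-s)$. Since $D(v/2)\ge0$, (F1) gives
$$\frac s2+\log\mu(u\le-s)\le\log\int e^{-v/2}d\mu\le J(v/2)-\frac12\int v\,d\mu\le2^{-1-1/n}s+\frac A2 .$$
This is (5.1).

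By (5.1) there is $s_1\le C_nA$ such that $v=\max(u,-s_1)$ satisfies $\int(v-u)d\mu\le1$. By (3.6), $\operatorname{Var}_\mu v\le C_nA$. Put
$$m(s)=\mu(v>s),\qquad y(s)=\int(v-s)_+d\mu,\qquad s_0=\int v\,d\mu+A/2 .$$
Chebyshev's inequality gives $m(s_0)\le C_n/A$. We may assume $C_n/A\le2^{-n}$, since otherwise $A$ is already bounded.

Let $s_0\le s<0$ satisfy $\mu(v=s)=0$, and write $m=m(s)>0$. Solve $\mathrm{MA}(w)=m^{-1}1_{\{v>s\}}\mu$ with $\sup w=0$. The function $f=(v-s)_+$ is $\omega$-psh and vanishes on the open set $\{v<s\}$. By (F2) and integration by parts,
$$(m^{-1/n}-1)\,y(s)\le\frac1{\mathsf V}\int f\,(\omega_w-\omega)\wedge\omega^{n-1}=\frac1{\mathsf V}\int w\,(\omega_f-\omega)\wedge\omega^{n-1}\le\int_{\{v>s\}}(-w)\,d\mu .$$
The last integral equals $m\,(I(w,0)-\int w\,d\mu)$. By (2.1) and (4.3), it is at most $m\,((n+1)\log\frac1m+A)$. Consequently
$$y\le K\,m^{1+1/(2n)},\qquad K=C_nA .$$
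By right continuity this holds on all of $[s_0,0)$.

Since $y'=-m$ almost everywhere, we get $(y^{1/(2n+1)})'\le-K^{-2n/(2n+1)}/(2n+1)$ on this interval. Integrating,
$$-s_0\le(2n+1)K\,m(s_0)^{1/(2n)}\le C_nA^{1-1/(2n)} .$$
This bound is trivial if $s_0\ge0$. Thus $-\int u\,d\mu\le1+A/2+C_nA^{1-1/(2n)}$. Taking the supremum over $u$ gives $A\le C_n$. ∎

**Lemma 5.2.** If $d(\mu,\mu_u)\le1/4$, then $J(u)\le D(u)+C_n\,d(\mu,\mu_u)^2$.

*Proof.* Normalize $\int e^{-u}d\mu=1$. Then
$$J(u)-D(u)=\int(u+e^{-u}-1)\,d\mu,\qquad d(\mu,\mu_u)^2=\int(1-e^{-u/2})^2d\mu .$$
By Markov's inequality, $u\ge\sup u-2A$ on a set of measure at least $1/2$. Since $\frac12(1-e^{-1})^2>\frac1{16}$, this forces $\sup u\le2A+2$. Finally, $x+e^{-x}-1\le C_n(1-e^{-x/2})^2$ for $x\le2A+2$. ∎

**Lemma 5.3.** If $J(u)\le R$, then $\operatorname{osc}Tu\le C(n,R)$.

*Proof.* Normalize $\int u\,d\mu=0$. By (2.1), there is $K=K(n)>1$ with $J(0,z)\le K(J(u)+J(u,z))$ for all $z$. Put $q=K/(K-1)$. By (2.3) and (4.3),
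$$-\int u\,\mathrm{MA}(z)=J(u)+J(0,z)-J(u,z)\le2R+\frac1q\mathrm{Ent}(\mathrm{MA}(z)|\mu).$$
Choosing $\mathrm{MA}(z)=\mu_{qu}$ gives $\int e^{-qu}d\mu\le e^{2qR}$.

Let $\nu=\mu_u$, so that $\nu\le e^{-u}\mu$ by Jensen's inequality. By Hölder's inequality and Lemma 5.1, there are $a,C>0$, depending only on $n$ and $R$, such that
$$\nu(z<-s)\le Ce^{-as}\quad\text{whenever }\sup z=0.\tag{5.2}$$

Let $w=Tu$ with $\sup w=0$, and put $m(s)=\nu(w<-s)$. Suppose $0<m(s)\le2^{-j}$ with $j\ge1$. Solve $\mathrm{MA}(z)=m(s)^{-1}1_{\{w<-s\}}\nu$ with $\sup z=0$, and let $t=2^{(1-j)/n}$.

On $\{w<-s\}$ we have $\mathrm{MA}(tz)\ge t^n\mathrm{MA}(z)\ge2\nu$. This set contains $S=\{w<tz-s\}$. The comparison principle gives $2\nu(S)\le\nu(S)$, so $\nu(S)=0$. By (5.2),
$$m(s+r_j)\le\nu(tz<-r_j)\le2^{-j-1}\quad\text{for }r_j=C(n,R)\,j\,2^{-j/n}.$$
Also by (5.2), $m(s)\le1/2$ for some $s\le C(n,R)$. Since $\sum r_j\le C(n,R)$, iteration gives $m(s)=0$ for some $s\le C(n,R)$. As $\nu$ has positive density, $w\ge-s$ almost everywhere, hence everywhere. ∎

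## 6. Proofs of Theorem A(1) and Corollary B

The bound $D\le J_G$ was proved in §4. We prove the lower bound.

**Step 1: regularization.** Let $u$ be bounded with $J(u)\le R$. In Steps 1 and 2, constants depend only on $n$ and $R$.

Put $w=T^2u$, normalized by $\int w\,d\mu=0$. Two applications of Lemma 5.3 give $|w|\le C$ and $\mathrm{MA}(w)=\mu_{Tu}\ge\mu/C$. By (2.5), (2.1) and $0\le D\le J$,
$$D(w)\le D(u),\qquad I(u,w)\le CD(u),\qquad J(w)\le CJ(u).\tag{6.1}$$

Let $(w_t)$ be the geodesic from $0$ to $w$, and let $t=1-\tau$ with $0<\tau<1$. By (2.2), $0\le tw-w_t\le C\tau$. Since $E(w_t)=tE(w)$,
$$\int(tw-w_t)\,\mathrm{MA}(w)=\tau J(0,w)-J(w_t,w)\le n\tau J(w).$$
Hence $\|tw-w_t\|^2\le C\tau^2J(w)$. By (3.6), also $\|w-tw\|^2\le C\tau^2J(w)$. So (4.1) gives
$$d(\mu_w,\mu_{w_{1-\tau}})^2\le\mathrm{Ent}(\mu_w|\mu_{w_{1-\tau}})\le C\tau^2J(u).\tag{6.2}$$

**Step 2: bounded energy.** We claim that
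$$J_G(w)\le D(w)+C\,d_G(\mu,\mu_w)^2.$$
If $d_G(\mu,\mu_w)<1/4$, this follows from Lemma 5.2 applied to the translates $g\cdot w$. Otherwise it follows from $J_G(w)\le\operatorname{osc}w\le C$.

By (2.1), $J_G(u)\le C(J_G(w)+I(u,w))$. Combining these bounds with (4.4) for $w$, (6.1) and (6.2), we obtain
$$J_G(u)\le C\Big(\frac{D(u)}{\kappa\tau}+\tau^2J(u)\Big).$$

Now assume only that $J_G(u)<R$. Apply the last inequality to translates $g\cdot u$ with $J(g\cdot u)\to J_G(u)$, and fix $\tau$ with $C\tau^2\le1/2$. This gives
$$D(u)\ge c(n,R)\,\kappa\,J_G(u)\quad\text{whenever }J_G(u)<R.\tag{6.3}$$

**Step 3: large energy.** We shorten a geodesic, as in [DR1]. Take $R=A+3\le C_n$, and let $u$ be bounded with $J_G(u)\ge R$. After translating by $G$ and adding a constant, we may assume $J(u)\le J_G(u)+1$ and $E(u)=0$. Then $\sup u\le J(u)+A$.

Let $(u_t)$ be the geodesic from $0$ to $u$. By (2.2), for every $g\in G$,
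$$J(u,k_g)-J(u_t,k_g)=\int(u-u_t)\,\mathrm{MA}(k_g)\le(1-t)(J(u)+A).$$
Therefore
$$tJ(u)-A-1\le J_G(u_t)\le J(u_t)\le tJ(u).$$
For $t=(A+2)/J(u)<1$ this gives $1\le J_G(u_t)<R$. By (4.2) and (6.3), $tD(u)\ge D(u_t)\ge c_n\kappa$. Hence $D(u)\ge c_n\kappa J(u)/(A+2)$, which is the required bound.

**Step 4: finite energy.** For $u\in\mathcal E^1$ let $u^j=\max(u,-j)$. Then $D(u^j)\to D(u)$, and $J_G(u)\le C_n(J_G(u^j)+I(u,u^j))$. Letting $j\to\infty$ proves Theorem A(1). ∎

**Proof of Corollary B.** (1) By the invariance of $M$,
$$\mathrm{Ent}(\mathrm{MA}(g\cdot u)|\mu)=M(u)+J(0,g\cdot u).$$
Hence $M\le H_G\le M+nJ_G$. By Theorem A, $c_n\kappa J_G\le D\le M$, which proves (1).

(2) Theorem A and (2.1) give $M(w)\ge c_n\kappa J(0,w)$. Equivalently, $\mathrm{Ent}(\mathrm{MA}(w)|\mu)\ge\gamma J(0,w)$. For bounded $u$, solve $\mathrm{MA}(w)=\mu_{\gamma u}$. Then
$$\log\int e^{-\gamma u}d\mu=-\gamma\int u\,\mathrm{MA}(w)-\mathrm{Ent}(\mathrm{MA}(w)|\mu)\le-\gamma\big(E(u)+J(u,w)\big)\le-\gamma E(u).$$
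Monotone convergence extends this to $\mathcal E^1$. By [DZ], $\delta(X,\Delta)$ is the supremum of the exponents $\gamma$ for which $\int e^{-\gamma(u-E(u))}d\mu$ is bounded on $\mathcal E^1$. ∎

## 7. Sharpness: proof of Theorem A(2)

**Step 1: $C_c^\infty(U)$ is dense in $W$.** By Guenancia–Păun [GP, Theorem A], $\omega$ is locally quasi-isometric to $\sum|z_j|^{-2a_j}i\,dz_j\wedge d\bar z_j$ with $0\le a_j<1$. So for $f\in W$ supported in a chart, $Q(f)$ is comparable to
$$\sum_j\int|f_{\bar j}|^2\prod_{l\ne j}|z_l|^{-2a_l}\,d\mathrm{Leb}.$$
The $j$-th weight does not depend on $z_j$. On almost every $z_j$-line, $f$ and $f_{\bar j}$ are in $L^2$ off the origin. The origin is removable, because cutoffs of small discs have bounded Dirichlet energy. Plancherel's theorem then gives $\int|f_j|^2=\int|f_{\bar j}|^2$ on that line.

By a partition of unity, $W$ is therefore stable under complex conjugation. A real $f\in W$ is the limit of its truncations. A bounded $f\in W$ is the limit of $\chi_kf$, since $Q(\chi_k)\to0$. Mollifying proves density. In particular, $L$ is the Friedrichs extension and has a basis of real eigenfunctions.

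**Step 2: test functions.** Let $f\in C_c^\infty(U)$ be real, and let $P$ be the orthogonal projection onto $\ker(L-1)$. As $\varepsilon\downarrow0$,
$$J(\varepsilon f)=\tfrac12\varepsilon^2Q(f)+O(\varepsilon^3),\qquad D(\varepsilon f)=\tfrac12\varepsilon^2\big(Q(f)-\operatorname{Var}_\mu f\big)+O(\varepsilon^3).$$
Choose $k=k_{g(\varepsilon)}$ with $J(\varepsilon f,k)\le J_G(\varepsilon f)+\varepsilon^3$. By (2.1) and $E(k)=0$, we have $\int k\,d\mu=J(k)=O(\varepsilon^2)$. By (3.6), a subsequence of $k/\varepsilon$ converges weakly in $W$ to some $v$.

Since $\omega_k^n=e^{-k}\omega^n$, the arithmetic–geometric mean inequality gives $\operatorname{tr}_\omega\omega_k\ge ne^{-k/n}\ge n-k$. So the two functions
$$k+\operatorname{tr}_\omega i\partial\bar\partial k\qquad\text{and}\qquad e^{-k}-1+k$$
are nonnegative. Each has integral $\int k\,d\mu=O(\varepsilon^2)$.

The first shows that $Lv=v$ as distributions on $U$, so $v\in\ker(L-1)$ by Step 1. The second shows that $\varepsilon^{-1}\int f(e^{-k}-1)d\mu\to-\langle Pf,v\rangle$.

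Now use (2.3), the bound $J(0,k)\ge Q(k)/(n(n+1))$, and $Q(v)=\|v\|^2$. Along the subsequence,
$$\liminf\frac{J_G(\varepsilon f)}{\varepsilon^2}\ge\frac{Q(f)}2+\frac{\|v\|^2}{n(n+1)}-\langle Pf,v\rangle\ge\frac{Q(f)}2-C_n\|Pf\|^2 .$$
Hence
$$c^*\big(Q(f)-2C_n\|Pf\|^2\big)\le Q(f)-\operatorname{Var}_\mu f.$$
Let $f$ tend in $W$ to a real eigenfunction with eigenvalue $\lambda$. This gives $c^*\lambda\le\lambda-1$, that is, $c^*\le\kappa$. ∎

**Remark 7.1.** Step 2 applies to any pair for which $C_c^\infty(U)$ is dense in $W$. This holds whenever the Friedrichs eigenfunctions have bounded gradient. Indeed, testing their equation against $\chi_kf$ with $f\in W$, and using $Q(\chi_k)\to0$, shows that they are eigenfunctions of $L$. Gradient bounds of this kind on singular spaces are studied in [GSS]; we do not use them.

## 8. Proof of Theorem C

Let $u$ be bounded with $J(u)\le R$, and let $w=T^2u$. Apply (2.4) to $z=w_{1-\tau}$ and the potential $Tw$. With (4.2), (6.1) and (6.2), this gives
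$$D(T^3u)\le M(Tw)\le D(w_{1-\tau})+\mathrm{Ent}(\mu_w|\mu_{w_{1-\tau}})\le(1-\tau)D(u)+C\tau^2J(u).$$
Minimize over the $G$-orbit of $u$, use Theorem A, and take $\tau$ to be a small multiple of $\kappa$. We obtain
$$D(T^3u)\le\big(1-c(n,R)\kappa\big)D(u)\quad\text{whenever }J_G(u)<R .$$

By (2.5), $D(u_j)$ is nonincreasing, so $J_G(u_j)$ is bounded by Theorem A. The last inequality then shows that $D(u_j)\to0$. Thus $J_G(u_j)<1$ for large $j$, and we may take $R=1$. With $\theta=1-c_n\kappa$ and (2.5), we get
$$I(u_j,u_{j+1})\le(n+1)D(u_j)\le C\theta^j .$$

By (2.1), $I$ is a quasi-metric on potentials modulo constants. Some positive power of any quasi-metric is comparable to a metric [MS]. Summing a geometric series therefore gives $I(u_j,u_l)\le C\theta^j$ for $l>j$. In particular $J(u_j)$ is bounded. By Lemma 5.3, the $u_j$, normalized by $\sup u_j=0$, are uniformly bounded.

Let $u$ be the $L^1$ limit of a subsequence $u_l$, and put $u_\infty=Tu$. Along this subsequence,
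$$I(u_{l+1},u_\infty)=\int(u_{l+1}-u_\infty)(\mu_u-\mu_{u_l})\to0 .$$
By (2.1), $J(u_j,u_\infty)\le I(u_j,u_\infty)\le C\theta^j$ for all $j$.

Upper semicontinuity of $E$ gives $D(u)=0$. By (2.5), $M(u_\infty)=D(u_\infty)=0$. Then (2.4) gives $\mathrm{MA}(u_\infty)=\mu_{u_\infty}$, which is the Kähler–Einstein equation. ∎
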